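\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\rht}{\mathrm{ht}}
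\newcommand{\spn}{\mathrm{span}}
\newcommand{\pair}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Nonvanishing of dihedral twists on $\GL(8)$]{Howe vectors and nonvanishing of dihedral twists of symplectic $L$-functions on $\GL(8)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field and $\Pi$ an automorphic representation of $\GL_8$ over $F$ of symplectic type. We prove that $L(1/2,\Pi\times\tau)\ne0$ for infinitely many cuspidal dihedral representations $\tau$ of $\GL_2$ of orthogonal type. In particular, any four cusp forms on $\PGL_2$ have a common nonvanishing dihedral twist. The proof uses Howe vectors to show that every globally generic cuspidal representation of $\SO_9$ has nonzero Bessel periods over anisotropic tori.
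\end{abstract}

\maketitle

\section*{Introduction}
Let $F$ be a number field with adele ring $\BA$. For a quadratic extension $E/F$, a character $\Lambda$ of $\BA_E^\times/E^\times\BA^\times$ is called anticyclotomic. Its automorphic induction $\tau_\Lambda$ to $\GL_2(\BA)$ is of orthogonal type, and is cuspidal exactly when $\Lambda^2\neq1$. A unitary cuspidal representation $\Pi$ of $\GL_{2n}(\BA)$ is of symplectic type if $L(s,\Pi,\wedge^2)$ has a pole at $s=1$. The central values $L(1/2,\Pi\times\tau_\Lambda)$ are those which the Gross--Prasad conjecture relates to Bessel periods on $\SO_{2n+1}\times\SO_2$. A basic problem is to show that, for a given $\Pi$, they are not all zero. We solve this problem for $2n=8$, and hence for $2n\le 8$.

\begin{thm}\label{main}
Let $\Pi_i$, $1\le i\le r$, be cuspidal automorphic representations of $\GL_{2n_i}(\BA)$ of symplectic type, with $2n_1+\dots+2n_r\le8$. Let $S$ be a finite set of finite places of odd residue characteristic, and for $v\in S$ let $E_v$ be a quadratic \'etale $F_v$-algebra. Then there are infinitely many quadratic fields $E/F$ with $E\otimes_FF_v\cong E_v$ for $v\in S$, each of which has an anticyclotomic character $\Lambda$ such that $\Lambda^2\ne1$ and
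$$L(1/2,\Pi_i\times\tau_\Lambda)\ne0\qquad\text{for all }1\le i\le r.$$
\end{thm}

Nothing is assumed about the local components, root numbers or central values of the $\Pi_i$. We deduce the theorem from the following statement about periods, which are defined in \S1.

\begin{thm}\label{bessel}
Let $\pi$ be an irreducible globally generic cuspidal representation of the split group $\SO_9(\BA)$, and let $S$ and $E_v$ be as above. There are infinitely many quadratic fields $E/F$ with these completions, each of which has an anticyclotomic character $\Lambda$ such that $\Lambda^2\ne1$ and $\pi$ has a nonzero $(E,\Lambda)$-Bessel period.
\end{thm}

For $2n=2$ much more precise results are known, see \cite{Wa,CV}. For $2n=4$, Bessel periods come from nonsingular Fourier coefficients along an abelian unipotent radical, and such coefficients exist by \cite{Li}. Saha and Schmidt \cite{SS} used Fourier coefficients of Yoshida lifts to find common nonvanishing dihedral twists of two holomorphic newforms, and Furusawa and Morimoto \cite{FM} proved the Gross--Prasad conjecture for $\SO_5\times\SO_2$. Jiang and Zhang \cite{JZ2} obtained nonvanishing character twists on unitary groups in at most four variables, and in more variables under a conjecture on Fourier coefficients. We follow their strategy of passing from Fourier coefficients to central values. On the analytic side, Radziwi\l\l\ and Yang \cite{RY} treat Dirichlet twists on $\GL_4$, and the preprint \cite{VO} approaches averages over ring class characters in general rank, for totally real $F$, through shifted convolution sums. We know of no published result of the above kind in degree $8$. To see the difficulty, note that the imaginary quadratic fields with discriminant of size $X$ have about $X^{3/2}$ class group characters, while $\Pi\times\tau_\Lambda$ then has conductor about $X^8$.

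The result has limits. We cannot fix $E$, and we do not control $E$ or $\Lambda$ at the archimedean and dyadic places. In particular $\Lambda$ may have infinite order. The problem for $2n>8$ is not settled here, see the remark at the end of \S5.

Our main tool is the theory of Howe vectors, which goes back to Howe and Rodier \cite{Ro} and was developed by Baruch \cite{Ba1,Ba2}. Zhang \cite{Zh} inserted these vectors into the local functional equation of a Rankin--Selberg integral, built on principal series of $\widetilde\SL_2$ in the case of $\Sp_{2n}$. He proved that the gamma factor of a highly ramified twist depends only on the central character. We insert them into a global functional equation. The Fourier coefficient of a cusp form on $\SO_9$ attached to the partition $(4,4,1)$ is an automorphic function on $\widetilde\SL_2$. Its constant term is built from the Whittaker coefficient and the Bessel coefficients for all $E$. A unipotent translate of a Howe vector makes this constant term live, at the places of $S$, near two points of the projective line. Near the first point the Whittaker coefficient survives. Near the second, only Bessel coefficients with the prescribed $E_v$ can occur. The functional equation of the Eisenstein series of a highly ramified character exchanges the two points. As in the stability theorem, the local construction is the same for every generic representation, which is why no local hypothesis appears.

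Several ideas are borrowed. Pairing a Fourier coefficient with an Eisenstein series on its rank one stabilizer is modelled on the spin integral of Bump and Ginzburg \cite{BG}. The use of functional equations to produce nonvanishing twists is surveyed in \cite{BFH}. The exchange of roots is due to Ginzburg, Rallis and Soudry \cite{GRS2}. We think of a Howe vector as localized at a nilpotent element, as in \cite{Ro,NV}.

In \S1 we define Bessel periods and quote the two theorems which connect them with $L$-functions. In \S2 we construct the local vectors. In \S3 we prove the required property of constant terms on $\widetilde\SL_2$. Theorem \ref{bessel} is proved in \S4, and Theorem \ref{main} in \S5.

\section*{Notations}
Fix a nontrivial character $\psi$ of $F\backslash\BA$. For an algebraic group $C$ over $F$, put $[C]=C(F)\backslash C(\BA)$. For a finite set $S$ of places, $\BA^S$ is the ring of adeles away from $S$.

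\subsection*{The group $\SO_9$}
Let $V$ have the ordered basis $e_1,e_2,e_3,e_4,e_0,e_{\bar4},e_{\bar3},e_{\bar2},e_{\bar1}$. We set $\bar0=0$ and $\bar{\bar i}=i$. Let $\pair{e_i,e_j}$ be $1$ if $j=\bar i$ and $0$ otherwise. Let $G=\SO(V)$, with Lie algebra $\fg$. Let $U$ be the upper triangular unipotent subgroup, with Lie algebra $\fu$, and let $B^-$ be the lower triangular Borel subgroup. We identify $\wedge^2V$ with $\fg$ by sending $e_i\wedge e_j$ to
$$X_{ij}:x\mapsto\pair{e_j,x}e_i-\pair{e_i,x}e_j.$$
Thus $X_{ij}=-X_{ji}$, and brackets are computed from
\begin{equation}\label{bracket}
[X,e_k\wedge e_l]=Xe_k\wedge e_l+e_k\wedge Xe_l .
\end{equation}
Let $X_{ij}^*$ be the linear form giving the coefficient of $X_{ij}$. We put
$$\nu=X_{1\bar2}^*+X_{2\bar3}^*+X_{3\bar4}^*,\qquad \lambda_0=\nu+X_{40}^*,\qquad \nu_D=\nu+DX_{34}^*\quad(D\in F).$$
The form $\lambda_0$ defines the generic character $\psi_U(u)=\psi(\lambda_0(\log u))$. An element $Z\in\fg$ defines a linear form $\lambda_Z$ by $\lambda_Z(X_{ij})=\pair{Ze_i,e_j}$, and $\lambda_{gZg^{-1}}=\lambda_Z\circ\Ad(g^{-1})$.

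\subsection*{The subgroup $\SL_2$}
Put $e_1'=e_{\bar4}$, $e_2'=-e_{\bar3}$, $e_3'=e_{\bar2}$, $e_4'=-e_{\bar1}$. We embed $\SL_2$ in $G$ by letting it fix $e_0$ and act by the standard representation on each plane with basis $(e_i,e_i')$. Its standard generators are
$$\be=X_{14}-X_{23},\qquad \bh=\sum_{i=1}^4X_{i\bar i},\qquad \bff=X_{\bar4\bar1}-X_{\bar3\bar2}.$$
Let $B^1=TU^1$ be the upper triangular Borel subgroup of $\SL_2$, and let $w=\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$, so that $w^{-1}e_i=e_i'$.

Give $e_i$ and $e_i'$ the degree $5-2i$ for $1\le i\le4$, and give $e_0$ the degree $0$. This defines an $\SL_2$-stable grading $\fg=\bigoplus\fg_j$. We have $\nu=\lambda_Z$ for the map $Z$ given by $e_i\mapsto e_{i+1}$, $e_i'\mapsto e'_{i+1}$ $(1\le i\le3)$ and $e_4,e_4',e_0\mapsto0$. Hence $\nu$ is $\SL_2$-invariant and vanishes on $\fg_j$ for $j\neq2$.

\subsection*{The metaplectic group}
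Let $\widetilde\SL_2(\BA)$ be the metaplectic double cover. We regard $\SL_2(F)$ and $U^1(\BA)$ as subgroups through their canonical splittings. The inverse image $\widetilde T(\BA)$ of $T(\BA)$ is abelian.

\section{Fourier coefficients and Bessel periods for $\SO_9$}
Let $\pi$ be an irreducible cuspidal representation of $G(\BA)$, realized on smooth cusp forms.

\subsection{Fourier coefficients}
By a \emph{pair} $(\fc,\lambda)$ we mean an $F$-subalgebra $\fc\subset\fg$ consisting of nilpotent elements, together with an $F$-linear form $\lambda$ which vanishes on $[\fc,\fc]$. For $\varphi\in\pi$ and $C=\exp\fc$, put
$$\varphi_{\fc,\lambda}(g)=\int_{[C]}\varphi(cg)\,\psi(-\lambda(\log c))\,dc .$$
The representation $\pi$ is globally generic if $\varphi_{\fu,\lambda_0}\ne0$ for some $\varphi$.

Let $S$ be a finite set of finite places, and write $\pi=\pi_S\otimes\pi^S$. We will keep the vector in $\pi_S$ fixed and let the other one vary.

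\begin{defn}
Let $\xi\in\pi_S$. The pair $(\fc,\lambda)$ \emph{vanishes at} $\xi$ if $\varphi_{\fc,\lambda}(1)=0$ for all $\varphi\in\xi\otimes\pi^S$. Equivalently, $\varphi_{\fc,\lambda}$ is zero on $G(\BA^S)$ for all such $\varphi$.
\end{defn}

\begin{lem}\label{expand}
Let $(\fc',\lambda)$ be a pair and $\fc\subset\fc'$ an ideal of codimension one. Then $(\fc,\lambda)$ vanishes at $\xi$ if and only if $(\fc',\lambda')$ vanishes at $\xi$ for every $F$-linear extension $\lambda'$ of $\lambda|_\fc$ to $\fc'$.
\end{lem}
\begin{proof}
Write $\fc'=\fc+FX$ and let $\varphi\in\xi\otimes\pi^S$. The function $r\mapsto\varphi_{\fc,\lambda}(\exp rX)$ is smooth on $F\backslash\BA$, and its Fourier coefficients are the numbers $\varphi_{\fc',\lambda'}(1)$. This gives the ``if'' part. If $(\fc,\lambda)$ vanishes at $\xi$, the function is zero on $F+\BA^S$. This set is dense in $\BA$ by weak approximation, so the function is zero.
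\end{proof}

\subsection{Bessel periods}
Let $\fn$ be the nilradical of the stabilizer of the flag spanned by $e_1,e_2,e_3$. It is spanned by all positive root vectors except $X_{40}$. For every $D\in F$, $(\fn,\nu_D)$ is a pair, and
$$\nu_D(e_3\wedge x)=\pair{x,e_4+De_{\bar4}},\qquad x\in\spn(e_4,e_0,e_{\bar4}).$$
Suppose that $2D$ is not a square, and put $E=F(\sqrt{2D})$. The orthogonal complement of $e_4+De_{\bar4}$ in $\spn(e_4,e_0,e_{\bar4})$ has the orthogonal basis $e_0$, $e_4-De_{\bar4}$, with norms $1$, $-2D$. Its special orthogonal group $G_D\subset G$ stabilizes $(\fn,\nu_D)$. It is an anisotropic torus with $G_D(F)\cong E^\times/F^\times$, and its Lie algebra is spanned by $X_{40}-DX_{\bar40}$. We identify the characters of the compact group $[G_D]$ with the anticyclotomic characters $\Lambda$ of $E$. The integral
$$\CB_{D,\Lambda}(\varphi)=\int_{[G_D]}\varphi_{\fn,\nu_D}(g)\Lambda(g)^{-1}dg$$
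is called an $(E,\Lambda)$-Bessel period.

The next two theorems are used only in \S5.

\begin{thm}[Ginzburg--Rallis--Soudry \cite{GRS1,GRS2}]\label{descent}
Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ be an isobaric representation of $\GL_8(\BA)$, where the $\Pi_i$ are pairwise distinct, cuspidal and of symplectic type. Then $\Pi$ is the functorial transfer of an irreducible globally generic cuspidal representation $\pi$ of $G(\BA)$.
\end{thm}

\begin{thm}[Jiang--Zhang {\cite[Theorem 5.7]{JZ1}}]\label{ggp}
Let $\pi$ and $\Pi$ be as in Theorem \ref{descent}. Suppose that $2D$ is not a square and $\Lambda^2\ne1$. If $\CB_{D,\Lambda}$ is not identically zero on $\pi$, then $L(1/2,\Pi\times\tau_\Lambda)\ne0$.
\end{thm}

This is one direction of the global Gan--Gross--Prasad conjecture, applied to $\SO_9\times\SO_2$ and the generic parameters $\Pi$ and $\tau_\Lambda$. The paper \cite{JZ1} works within Arthur's classification \cite{Ar}. Only quasi-split groups occur in our case.

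\section{Howe vectors for $\SO_9$}
In this section $v$ is a finite place of odd residue characteristic $p$. Let $\CO$ be the ring of integers of $F_v$ and $\CP$ its maximal ideal. Let $\pi_v$ be an irreducible generic representation of $G(F_v)$, with a nonzero $\psi_U$-Whittaker functional $\ell_v$.

\subsection{Vectors of a given type}
Let $m\geq1$. Choose $y\in F_v^\times$ such that $y^{-1}\CP^{2m}$ is the largest fractional ideal on which $\psi_v$ is trivial. We take $m$ so large that $y\in\CO$. Put
$$K_m=G(F_v)\cap(1+\mathrm{Mat}_9(\CP^m)),\qquad d=\diag(y^{-4},y^{-3},\dots,y^3,y^4)\in G(F_v).$$
Let $\fg(\CO)$ be the $\CO$-span of the $X_{ij}$. For $k\in K_m$, the element $(k-k^{-1})/2$ lies in $\CP^m\fg(\CO)$ and is congruent to $k-1$ modulo $\CP^{2m}$. Hence every $\CO$-linear form $\lambda:\fg(\CO)\to\CO$ defines a character
$$\eta_\lambda(k)=\psi_v\Big(y^{-1}\lambda\Big(\frac{k-k^{-1}}2\Big)\Big)$$
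of $K_m$. We say that $\xi\in\pi_v$ has \emph{type} $\lambda$ if
$$\pi_v(dkd^{-1})\xi=\eta_\lambda(k)\xi\qquad\text{for all }k\in K_m.$$
If $\xi$ has type $\lambda$ and $g\in G(\CO)$, then $\pi_v(dgd^{-1})\xi$ has type $\lambda\circ\Ad(g^{-1})$.

For a root vector $X=X_{ij}$ we have $\Ad(d)X=y^{-\rht(X)}X$, where $\rht$ is the usual height. Put $L_v(X)=y^{-\rht(X)}\CP^m$.

\begin{lem}\label{roots}
Let $\xi$ have type $\lambda$, and let $X,Y$ be root vectors of the form $X_{ij}$.
\begin{enumerate}
\item For $r\in L_v(X)$ we have $\pi_v(\exp rX)\xi=\psi_v(y^{\rht(X)-1}\lambda(X)r)\,\xi$.
\item If $\rht(X)+\rht(Y)=1$, then $L_v(X)$ and $L_v(Y)$ are the annihilators of each other for the pairing $(r,s)\mapsto\psi_v(rs)$.
\end{enumerate}
\end{lem}
\begin{proof}
The element $k=d^{-1}\exp(rX)d=\exp(ry^{\rht(X)}X)$ lies in $K_m$. Since $X^3=0$, we have $(k-k^{-1})/2=ry^{\rht(X)}X$. This gives (1). For (2), note that $L_v(X)L_v(Y)=y^{-1}\CP^{2m}$.
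\end{proof}

The vectors in the next lemma are the usual Howe vectors, see \cite{Ba2} or \cite[\S2]{Zh}.

\begin{lem}\label{howe}
For all large $m$ there is a vector $\xi_0\in\pi_v$ of type $\lambda_0$ with $\ell_v(\xi_0)=1$.
\end{lem}
\begin{proof}
Choose $\xi_1$ with $\ell_v(\xi_1)=1$, and let $m$ be so large that $K_m$ fixes $\xi_1$. Put $H=dK_md^{-1}$ and $\eta(h)=\eta_{\lambda_0}(d^{-1}hd)$. The Iwahori decomposition gives $H=(H\cap U)(H\cap B^-)$. The character $\eta$ is trivial on $H\cap B^-$ and equals $\psi_U$ on $H\cap U$. Since $y\in\CO$, the group $H\cap B^-$ lies in $K_m$ and fixes $\xi_1$. With probability measures we get
$$\xi_0:=\int_H\eta(h)^{-1}\pi_v(h)\xi_1\,dh=\int_{H\cap U}\psi_U(u)^{-1}\pi_v(u)\xi_1\,du .$$
The first expression shows that $\xi_0$ has type $\lambda_0$, and the second that $\ell_v(\xi_0)=1$.
\end{proof}

\subsection{A translate of the Howe vector}
\begin{defn}
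A form $\lambda:\fg(\CO)\to\CO$ is \emph{adapted} if $\lambda(\bh)\in\CO^\times$ and $\lambda$ vanishes on
$$X_{ij},\ X_{\bar i\bar j}\quad(1\le i<j\le4),\qquad X_{i0},\ X_{\bar i0}\quad(1\le i\le 4),$$
with the possible exception of $X_{34}$, $X_{40}$, $X_{\bar1\bar2}$, $X_{\bar10}$.
\end{defn}

An adapted form vanishes on $\be$ and $\bff$. The element $w$ sends $\bh$ to $-\bh$ and, up to sign, exchanges $e_i$ and $e_{\overline{5-i}}$. So if $\lambda$ is adapted, then $\lambda'=\lambda\circ\Ad(w^{-1})$ is adapted, and
\begin{equation}\label{flipped}
\lambda'(X_{34})=\lambda(X_{\bar1\bar2}),\qquad \lambda'(X_{40})=-\lambda(X_{\bar10}).
\end{equation}

\begin{lem}\label{nilp}
For every $t\in\CO$ there is $u\in U(\CO)$ such that $\lambda=\lambda_0\circ\Ad(u^{-1})$ is adapted and
$$\lambda(X_{\bar10})=1+2t-t^2,\qquad\lambda(X_{\bar1\bar2})=2t(1+3t+t^2).$$
\end{lem}
\begin{proof}
For $p_1,\dots,p_4,a,b\in\CO$, define $Z$ by $Ze_i=e_{i+1}$ for $1\le i\le 3$ and
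\begin{align*}
Ze_4&=e_0-p_1e_4-p_2e_3-p_3e_2-p_4e_1,& Ze_0&=-e_{\bar4}-ae_1,\\
Ze_{\bar4}&=-e_{\bar3}+p_1e_{\bar4},& Ze_{\bar3}&=-e_{\bar2}+p_2e_{\bar4},\\
Ze_{\bar2}&=-e_{\bar1}+p_3e_{\bar4}-be_1,& Ze_{\bar1}&=p_4e_{\bar4}+ae_0+be_2.
\end{align*}
Then $Z\in\fg(\CO)$. The form $\lambda_Z$ satisfies the vanishing conditions in the definition of an adapted form, and
$$\lambda_Z(\bh)=-p_1,\qquad\lambda_Z(X_{\bar10})=a,\qquad\lambda_Z(X_{\bar1\bar2})=b.$$
Let $Z_0$ be the element obtained by setting all six parameters to zero. Then $\lambda_{Z_0}=\lambda_0$.

We choose the parameters so that $Z$ is nilpotent. Put $P(x)=x^4+p_1x^3+p_2x^2+p_3x+p_4$ and $Q(x)=xP(x)+a$. By the formulas above, $e_0,e_{\bar4},e_{\bar3},e_{\bar2},e_{\bar1}$ are obtained by applying to $e_1$ the following polynomials in $Z$:
$$P,\qquad -Q,\qquad (x-p_1)Q,\qquad -(x^2-p_1x+p_2)Q,\qquad (x^3-p_1x^2+p_2x-p_3)Q-b.$$
So $e_1$ is a cyclic vector. The formula for $Ze_{\bar1}$ shows that the characteristic polynomial of $Z$ is $P(-x)Q(x)-aP(x)-2bx$, which equals
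\begin{multline*}
x^9+(2p_2-p_1^2)x^7+(p_2^2+2p_4-2p_1p_3)x^5\\+(2p_2p_4-p_3^2-2ap_1)x^3+(p_4^2-2ap_3-2b)x .
\end{multline*}
Take
$$p_1=p_2=2,\quad p_3=2+2t,\quad p_4=2+4t,\quad a=1+2t-t^2,\quad b=2t(1+3t+t^2).$$
All four lower coefficients vanish, so $Z^9=0$. Also $\lambda_Z(\bh)=-2$ is a unit, so $\lambda_Z$ is adapted.

Define $u$ by $u(Z_0^ie_1)=Z^ie_1$ for $0\le i\le8$. Up to sign, the vectors $Z_0^ie_1$ form our ordered basis. Since $Z-Z_0$ is upper triangular, $u$ is upper triangular unipotent with entries in $\CO$. It follows that $\pair{e_1,Z^ke_1}$ is $0$ for $k<8$ and $1$ for $k=8$. It is $0$ for $k>8$ because $Z^9=0$. Hence $\pair{Z^ie_1,Z^je_1}=(-1)^i\delta_{i+j,8}$, and the same holds for $Z_0$. Thus $u\in U(\CO)$. Finally $Z=uZ_0u^{-1}$, so $\lambda_Z=\lambda_0\circ\Ad(u^{-1})$.
\end{proof}

On the plane with basis $(e_i,e_i')$, the element $d$ acts by $y^i\diag(y^{-5},1)$. Hence $d$ normalizes $\SL_2(F_v)$ and $B^1(F_v)$, and $w_v=dwd^{-1}$ is an antidiagonal element of $\SL_2(F_v)$.

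\begin{prop}\label{local}
Let $t\in\CP$. For all large $m$ there is a vector $\xi_v\in\pi_v$ with the following properties.
\begin{enumerate}
\item $\xi_v$ has an adapted type $\lambda_v$, and $\ell_v(\xi_v)\ne0$.
\item $\xi_v'=\pi_v(w_v)\xi_v$ has an adapted type $\lambda_v'$, with $\lambda_v'(X_{34})\in2t(1+\CP)$ and $\lambda_v'(X_{40})\in\CO^\times$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\xi_v=\pi_v(dud^{-1})\xi_0$, with $\xi_0$ from Lemma \ref{howe} and $u$ from Lemma \ref{nilp}. Then $\ell_v(\xi_v)=\psi_U(dud^{-1})\neq0$. Part (2) follows from \eqref{flipped}.
\end{proof}

\section{A property of constant terms on $\widetilde\SL_2$}
Let $S$ be a nonempty finite set of finite places of odd residue characteristic. For each $v\in S$ fix $m,y,d$ as in \S2 and an adapted form $\lambda_v$. Put
$$J_v=d(K_m\cap\SL_2(F_v))d^{-1},\qquad T_v^1=J_v\cap T(F_v),\qquad \eta_v(dkd^{-1})=\eta_{\lambda_v}(k).$$
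Since $\lambda_v(\be)=\lambda_v(\bff)=0$, for a $2\times2$ matrix $k=(k_{ij})\equiv1\bmod\CP^m$ in $\SL_2(F_v)$ we have
\begin{equation}\label{eta}
\eta_v(dkd^{-1})=\psi_v\big(y^{-1}\lambda_v(\bh)(k_{11}-k_{22})/2\big).
\end{equation}
In particular $\eta_v^2$ is nontrivial on $T_v^1$.

As $p$ is odd, the metaplectic cover splits over the pro-$p$ group $J_v$, and its splitting over any closed subgroup of $J_v$ is unique. We regard $J_v$ as a subgroup of $\widetilde\SL_2(\BA)$. By uniqueness, this splitting is compatible with conjugation and with the splitting of $U^1$. Fix a lift $w_S$ of $\prod_{v\in S}w_v$.

In this section $f$ is a smooth, rapidly decreasing genuine function on $\SL_2(F)\backslash\widetilde\SL_2(\BA)$ such that
\begin{equation}\label{ftype}
f(gk)=\eta_v(k)f(g)\qquad(k\in J_v,\ v\in S).
\end{equation}
Let $f_0(g)=\int_{[U^1]}f(ng)\,dn$ be its constant term. For $g\in\widetilde\SL_2(\BA)$, let $g_v$ be its image in $\SL_2(F_v)$.

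\begin{lem}\label{cells}
Let $v\in S$ and $t\in T_v^1$.
\begin{enumerate}
\item If $f_0(g)\ne0$, then $g_v\in B^1(F_v)J_v$ or $g_v\in B^1(F_v)w_vJ_v$.
\item If $g_v\in B^1(F_v)J_v$, then $f_0(tg)=\eta_v(t)f_0(g)$.
\end{enumerate}
\end{lem}
\begin{proof}
By the Iwasawa decomposition, $g_v=b\,d\kappa d^{-1}$ with $b\in B^1(F_v)$ and $\kappa=(\kappa_{ij})\in\SL_2(\CO)$. For $r\in\CP^m$, the element
$$k=d\kappa^{-1}\begin{pmatrix}1&r\\&1\end{pmatrix}\kappa d^{-1}$$
lies in $J_v\cap g_v^{-1}U^1(F_v)g_v$. So $f_0(g)=f_0(gk)$, and \eqref{eta} gives
$$f_0(g)=\psi_v(y^{-1}\lambda_v(\bh)\kappa_{21}\kappa_{22}r)f_0(g).$$
If $f_0(g)\ne0$, then $\kappa_{21}\kappa_{22}\in\CP^m$. One of the two entries is a unit, so the other lies in $\CP^m$. These two cases give the two double cosets in (1). Part (2) follows from \eqref{ftype}, because $T$ normalizes $U^1$ and $\widetilde T(\BA)$ is abelian.
\end{proof}

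\begin{thm}\label{const}
If $f_0(w_Sg)=0$ for all $g$ lying over $\SL_2(\BA^S)$, then $f_0(1)=0$.
\end{thm}
\begin{proof}
By weak approximation, $T(\BA)=T(F)T(\BA^S)\prod_{v\in S}T_v^1$. The function $f_0$ is left invariant under $T(F)U^1(\BA)$, and $w_v$ normalizes $T_v^1$. So the hypothesis implies
\begin{equation}\label{zero}
f_0(g)=0\quad\text{if }g_v\in B^1(F_v)w_vJ_v\text{ for all }v\in S.
\end{equation}

Let $\delta$ be the modulus character of $B^1(\BA)$. For a unitary genuine character $\mu$ of $T(F)\backslash\widetilde T(\BA)$, put $\mu_s=\mu\delta^{s/2}$, and let $I(\mu_s)$ be the normalized induced representation of $\widetilde\SL_2(\BA)$. We use sections $\sigma_s\in I(\mu_s)$ which are finite under the standard maximal compact subgroup. The Eisenstein series $\CE(g,\sigma_s)$ converges for $\mathrm{Re}(s)>1$ and continues meromorphically. Away from its poles it has moderate growth, locally uniformly in $s$. It satisfies
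\begin{equation}\label{fe}
\CE(g,\sigma_s)=\CE(g,M(s)\sigma_s),\qquad M(s):I(\mu_s)\to I(({}^w\mu)_{-s}),
\end{equation}
where ${}^w\mu(t)=\mu(w^{-1}tw)$. See \cite[Chapter IV]{MW}, which includes finite central covers. Since $f$ is rapidly decreasing,
$$\CZ(\sigma_s)=\int_{[\SL_2]}f(g)\CE(g,\sigma_s)\,dg$$
is meromorphic in $s$. For $\mathrm{Re}(s)>1$ it unfolds to
$$\CZ(\sigma_s)=\int_{B^1(\BA)\backslash\SL_2(\BA)}\hat f(\mu_s,g)\sigma_s(g)\,dg,\qquad
\hat f(\mu_s,g)=\int_{[T]}f_0(tg)\mu_s(t)\delta(t)^{-1/2}dt.$$
This is the natural pairing of $\hat f(\mu_s,\cdot)\in I(\mu_s^{-1})$ with $\sigma_s$. Thus, in this range, $\CZ$ vanishes on $I(\mu_s)$ if and only if $\hat f(\mu_s,\cdot)=0$.

Call $\mu$ \emph{positive} if $\mu=\eta_v$ on $T_v^1$ for all $v\in S$, and \emph{negative} if $\mu=\eta_v^{-1}$ on $T_v^1$ for all $v\in S$.

Let $\mu$ be positive and $\mathrm{Re}(s)>1$. We claim that $\hat f(\mu_s,g)=0$ for all $g$. If $g_v\in B^1(F_v)J_v$ for some $v\in S$, then by Lemma \ref{cells}(2) the integrand transforms under $T_v^1$ by the nontrivial character $\eta_v^2$, so the integral is zero. Otherwise the integrand itself is zero, by Lemma \ref{cells}(1) and \eqref{zero}. This proves the claim. By continuation, $\CZ$ vanishes on all meromorphic sections of $I(\mu_s)$.

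Let $\mu$ be negative. Then ${}^w\mu$ is positive. By \eqref{fe}, $\CZ$ vanishes on $I(\mu_s)$, and therefore $\hat f(\mu_s,1)=0$ for $\mathrm{Re}(s)>1$. If $\mu$ is not negative, then $\hat f(\mu_s,1)=0$ by Lemma \ref{cells}(2).

Take $s=2$. The genuine function $t\mapsto f_0(t)\delta(t)^{1/2}$ on $T(F)\backslash\widetilde T(\BA)$ is continuous. It is integrable because $f$ is bounded and rapidly decreasing. We have shown that its Fourier transform is zero. Hence $f_0(1)=0$.
\end{proof}

\section{Nonvanishing of Bessel periods}
We keep the set $S$ and the local notation of \S3. Let $\pi$ be an irreducible cuspidal representation of $G(\BA)$. We call $\xi=\bigotimes_{v\in S}\xi_v\in\pi_S$ \emph{adapted} if each $\xi_v$ has an adapted type. In that case $\xi'=\bigotimes_{v\in S}\pi_v(w_v)\xi_v$ is also adapted.

\subsection{Exchange of roots}
Put
$$\fa=\spn(X_{12},X_{13},X_{10},X_{1\bar4},X_{1\bar3},X_{1\bar2},X_{20},X_{2\bar4},X_{2\bar3},X_{3\bar4}),$$
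and consider the following spaces of dimension $14$:
\begin{align*}
\fc_0&=\fa+\spn(X_{14}-X_{23},\,X_{\bar2\bar4},\,X_{\bar3\bar4},\,X_{\bar40}),&
\fc_1&=\fa+\spn(X_{14},\,X_{23},\,X_{\bar3\bar4},\,X_{\bar40}),\\
\fc_2&=\fa+\spn(X_{14},\,X_{23},\,X_{24},\,X_{\bar40}),&
\fc_3&=\fa+\spn(X_{14},\,X_{23},\,X_{24},\,X_{30}).
\end{align*}
The two ends of this list satisfy
$$\fc_0=\fg_{\ge2}+FX_{20}+F\be,\qquad \fn=\fc_3+FX_{34}.$$
For $k=1,2,3$ put $\fb_k=\fc_{k-1}\cap\fc_k$. Then $\fc_k=\fb_k+FX_k$ and $\fc_{k-1}=\fb_k+FY_k$, with $X_k,Y_k$ as in the table. The last two columns list spanning vectors and follow from \eqref{bracket}.
$$\begin{array}{c|c|c|l|l}
k&X_k&Y_k&[X_k,\fb_k]&[Y_k,\fb_k]\\ \hline
1&X_{14}&X_{\bar2\bar4}&X_{12},\ X_{13},\ X_{1\bar3},\ X_{10}&X_{1\bar4},\ X_{\bar40},\ X_{\bar3\bar4},\ X_{1\bar2}-X_{3\bar4}\\
2&X_{24}&X_{\bar3\bar4}&X_{12},\ X_{14},\ X_{23},\ X_{20}&X_{1\bar4},\ X_{1\bar3},\ X_{2\bar4}\\
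3&X_{30}&X_{\bar40}&X_{13},\ X_{23},\ X_{10},\ X_{20}&X_{1\bar4},\ X_{2\bar4},\ X_{10},\ X_{20}
\end{array}$$
Moreover $[X_k,Y_k]=-X_{k\,\overline{k+1}}$. In particular $\nu([X_k,Y_k])=-1$ and $\rht(X_k)+\rht(Y_k)=1$.

\begin{lem}\label{heis}
For $k=1,2,3$, the space $\fd_k=\fb_k+FX_k+FY_k$ is a subalgebra consisting of nilpotent elements, and $[\fd_k,\fb_k]\subset\fb_k\cap\ker\nu$. In particular $(\fc_k,\nu)$ is a pair for $0\le k\le3$.
\end{lem}
\begin{proof}
By the table, the inclusion follows once $[\fb_k,\fb_k]\subset\fb_k\cap\ker\nu$. We check this for $k=3,2,1$ in turn. For $k=3$ it holds because $[\fn,\fn]\subset\fb_3\subset\fn$. Hence $[\fc_2,\fc_2]\subset\fc_2\cap\ker\nu$. The root of $X_{24}$ is not a sum of two roots of $\fc_2$, which gives the case $k=2$. Hence $[\fc_1,\fc_1]\subset\fc_1\cap\ker\nu$. Brackets in $\fb_1\subset\fg_{\ge1}+F\be$ have positive degree, and $\fc_1\cap\fg_{\ge1}\subset\fb_1$. This gives the case $k=1$. The same induction shows that $\fd_k$ is solvable. It is spanned by nilpotent elements, so all its elements are nilpotent by Lie's theorem.
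\end{proof}

The next statement is the exchange of roots of \cite[Lemma 7.1]{GRS2}. The additional point is that an adapted vector does not have to be changed.

\begin{prop}\label{exchange}
Let $\xi$ be adapted. Then $(\fc_0,\nu)$ vanishes at $\xi$ if and only if $(\fc_3,\nu)$ does.
\end{prop}
\begin{proof}
Fix $k$, put $\fb=\fb_k$, and let $(X,Y)$ be $(X_k,Y_k)$ or $(Y_k,X_k)$. Assume that $(\fb+FX,\nu)$ vanishes at $\xi$. It suffices to prove the same for $(\fb+FY,\nu)$.

Let $\varphi\in\xi\otimes\pi^S$, and put $h(s)=\varphi_{\fb+FX,\nu}(\exp sY)$ for $s\in\BA$. By Lemma \ref{heis}, $\fd_k/(\fb\cap\ker\nu)$ is a Heisenberg algebra. Fourier expansion along $\exp(\BA X)$ therefore gives
\begin{equation}\label{series}
\varphi_{\fb,\nu}(\exp sY)=\sum_{\gamma\in F}h(s+\gamma).
\end{equation}
Adapted forms vanish on $X$ and $Y$. By Lemma \ref{roots}(1), $\xi_v$ is fixed by $\exp(L_v(X)X)$ and by $\exp(L_v(Y)Y)$. For $v\in S$ and $r\in L_v(X)$, the Heisenberg relation gives
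$$h(s)=\varphi_{\fb+FX,\nu}(\exp(sY)\exp(rX))=\psi_v(\pm rs_v)h(s).$$
By Lemma \ref{roots}(2), $h(s)=0$ unless $s_v\in L_v(Y)$ for all $v\in S$. In the remaining case $h(s)=h(s^S)$, where $s^S\in\BA^S$ is the part of $s$ outside $S$, and this is zero by assumption. So $h=0$. Integrating \eqref{series} over $F\backslash\BA$ gives $\varphi_{\fb+FY,\nu}(1)=0$.
\end{proof}

\subsection{The Fourier coefficient attached to $(4,4,1)$}
Let $R=\exp\fg_{\ge1}$. We have $\fg_1=\spn(X_{20},X_{\bar30})$ and $[X_{20},X_{\bar30}]=-X_{2\bar3}$. Thus the quotient of $R$ by $\exp(\fg_{\ge2}\cap\ker\nu)$ is the Heisenberg group in three variables, with the standard action of $\SL_2$.

Put $x(s)=\exp(sX_{\bar30})$ and $C_0=\exp\fc_0$. The group $RU^1$ is the semidirect product of $C_0$ and $\{x(s)\}$. Let $\omega$ be the Weil representation of $R(\BA)\rtimes\widetilde\SL_2(\BA)$ on $\CS(\BA)$, in the Schr\"odinger model for which
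\begin{equation}\label{weil}
(\omega(x(s))\Phi)(z)=\Phi(z+s),\qquad(\omega(c)\Phi)(0)=\psi(-\nu(\log c))\Phi(0)\quad(c\in C_0(\BA)).
\end{equation}
The theta function $\theta_\Phi(g)=\sum_{z\in F}(\omega(g)\Phi)(z)$ is left invariant under $R(F)\rtimes\SL_2(F)$. For $\varphi\in\pi$, put
\begin{equation}\label{deff}
f(g)=\int_{[R]}\varphi(rg)\theta_\Phi(rg)\,dr,\qquad g\in\widetilde\SL_2(\BA).
\end{equation}

\begin{lem}\label{unfold}
The function $f$ is a smooth, rapidly decreasing genuine function on $\SL_2(F)\backslash\widetilde\SL_2(\BA)$. Its constant term is
$$f_0(g)=\int_\BA\varphi_{\fc_0,\nu}(x(s)g)\,(\omega(g)\Phi)(s)\,ds .$$
\end{lem}
\begin{proof}
In the first assertion only the decay needs proof. Let $g$ lie over $n\,\diag(a,a^{-1})k$ in a Siegel set. The group $RU^1$ fixes $e_1$, so $(rg)^{-1}$ maps the rational vector $e_1$ to a vector of height $\asymp|a|^{-1}$. Hence every element of $G(F)rg$ has norm $\gg|a|$, uniformly in $r$. The claim follows because $\varphi$ is rapidly decreasing and $\theta_\Phi$ has moderate growth.

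The constant term is an integral over $[RU^1]$. By \eqref{weil}, $\theta_\Phi(g)$ is the sum of $(\omega(\gamma g)\Phi)(0)$ over $\gamma\in C_0(F)\backslash(RU^1)(F)$. Unfolding this sum gives the formula. The integrals converge absolutely since $\varphi$ is bounded.
\end{proof}

\begin{prop}\label{flip}
Let $\xi$ be adapted. If $(\fc_0,\nu)$ vanishes at $\xi'$, then it vanishes at $\xi$.
\end{prop}
\begin{proof}
For $v\in S$ let $\Phi_v$ be the characteristic function of $L_v(X_{\bar30})$. The heights of $X_{20}$ and $X_{\bar30}$ are $3$ and $-2$. By Lemma \ref{roots}(2), the lattice
$$L_v(X_{20})X_{20}+L_v(X_{\bar30})X_{\bar30}=\Ad(d)\big(\CP^m\fg_1(\CO)\big)$$
is self-dual, and $\Phi_v$ spans the space of vectors fixed by it. The group $d\,\SL_2(\CO)d^{-1}$ stabilizes this lattice. Since the residue characteristic is odd, this group has a lift to $\widetilde\SL_2(F_v)$ which fixes $\Phi_v$, see \cite[Chapter 2, II.8--II.10]{MVW}. Thus $J_v$ fixes $\Phi_v$, and a lift of $w_v$ fixes it up to sign.

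Let $\varphi\in\xi\otimes\pi^S$ and $\Phi=\bigotimes_{v\in S}\Phi_v\otimes\Phi^S$, where $\Phi^S\in\CS(\BA^S)$ is arbitrary. The function $f$ in \eqref{deff} satisfies \eqref{ftype}, with $\lambda_v$ the type of $\xi_v$. Let $\varphi'\in\xi'\otimes\pi^S$ be the right translate of $\varphi$ by $\prod_{v\in S}w_v$. By Lemma \ref{roots}(1), both $\xi_v$ and $\xi_v'$ are fixed by $x(s)$ for $s\in L_v(X_{\bar30})$. So for $g$ lying over $\SL_2(\BA^S)$, Lemma \ref{unfold} gives
\begin{align}
f_0(g)&=c\int_{\BA^S}\varphi_{\fc_0,\nu}(x(s)g)\,(\omega(g)\Phi^S)(s)\,ds,\label{one}\\
f_0(w_Sg)&=\pm c\int_{\BA^S}\varphi'_{\fc_0,\nu}(x(s)g)\,(\omega(g)\Phi^S)(s)\,ds,\label{two}
\end{align}
with a constant $c>0$. The right side of \eqref{two} is zero by hypothesis. Theorem \ref{const} now gives $f_0(1)=0$. Since $\Phi^S$ is arbitrary, \eqref{one} shows that $\varphi_{\fc_0,\nu}(1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{bessel}}
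Let $\pi$ be globally generic. Choose a finite place $v_0\notin S$ of odd residue characteristic. Add it to $S$, and let $E_{v_0}$ be a ramified quadratic extension of $F_{v_0}$. It is enough to produce one pair $(E,\Lambda)$ for the enlarged set. Indeed, $E$ is then ramified at $v_0$, and there are infinitely many choices of $v_0$.

For $v\in S$ choose a nonzero $t_v\in\CP$ with $E_v\cong F_v[z]/(z^2-t_v)$. Apply Proposition \ref{local} with $t=t_v$ and with $m$ larger than the valuation of $t_v$. This gives adapted vectors $\xi,\xi'\in\pi_S$.

By uniqueness of local Whittaker functionals, the global Whittaker functional is the product of the $\ell_v$, $v\in S$, and a nonzero functional on $\pi^S$. Since $\ell_v(\xi_v)\ne0$, the pair $(\fu,\lambda_0)$ does not vanish at $\xi$. We now argue in five steps.
\begin{enumerate}
\item By Lemma \ref{expand}, applied to $\fn\subset\fu$ and then to $\fc_3\subset\fn$, $(\fc_3,\nu)$ does not vanish at $\xi$.
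\item By Proposition \ref{exchange}, $(\fc_0,\nu)$ does not vanish at $\xi$.
\item By Proposition \ref{flip}, $(\fc_0,\nu)$ does not vanish at $\xi'$.
\item By Proposition \ref{exchange}, $(\fc_3,\nu)$ does not vanish at $\xi'$.
\item By Lemma \ref{expand}, there are $D\in F$ and $\varphi\in\xi'\otimes\pi^S$ with $\varphi_{\fn,\nu_D}(1)\ne0$.
\end{enumerate}

We determine the square class of $D$ at $v\in S$. Put $D_v=\lambda_v'(X_{34})\in2t_v(1+\CP)$. The height of $X_{34}$ is $3$. We evaluate $\varphi_{\fn,\nu_D}(\exp rX_{34})$ by left equivariance and by Lemma \ref{roots}(1), and get
$$\psi_v(Dr)=\psi_v(y^2D_vr)\qquad\text{for all }r\in y^{-3}\CP^m .$$
Hence
\begin{equation}\label{Dclass}
Dy^{-2}\in D_v+\CP^m\subset2t_v(1+\CP).
\end{equation}
The elements of $1+\CP$ are squares, so $2D\in t_vF_v^{\times2}$. Taking $v=v_0$, we see that $2D$ is not a square in $F$. Thus $E=F(\sqrt{2D})$ is a quadratic field, and $E\otimes_FF_v\cong E_v$ for all $v\in S$.

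The restriction of $\varphi_{\fn,\nu_D}$ to the compact abelian group $[G_D]$ is continuous and nonzero. So $\CB_{D,\Lambda}(\varphi)\ne0$ for some $\Lambda$. It remains to show that $\Lambda^2\ne1$. Let $v\in S$, and put
$$Y=X_{40}-Dy^{-2}X_{\bar40},\qquad k_r=(1+rY/2)(1-rY/2)^{-1}\quad(r\in\CP^m).$$
By \eqref{Dclass}, $Y\in\fg(\CO)$. So $k_r\in K_m$ and $k_r\equiv1+rY\bmod\CP^{2m}$. Since $\Ad(d)Y=y^{-1}(X_{40}-DX_{\bar40})$, the element $dk_rd^{-1}$ lies in $G_D(F_v)$. It acts on $\xi'_v$ by $\eta_{\lambda_v'}(k_r)$, and $\lambda_v'(X_{\bar40})=0$. As $\CB_{D,\Lambda}(\varphi)\ne0$, we obtain
$$\Lambda_v(dk_rd^{-1})=\psi_v\big(y^{-1}\lambda_v'(X_{40})\,r\big)\qquad(r\in\CP^m).$$
Here $2\lambda_v'(X_{40})$ is a unit and $\psi_v$ is nontrivial on $y^{-1}\CP^m$. Therefore $\Lambda_v^2\ne1$. \qed

\section{Nonvanishing of central values}
\begin{proof}[Proof of Theorem \ref{main}]
After removing repetitions we may assume that the $\Pi_i$ are pairwise distinct. There are infinitely many cuspidal representations of $\PGL_2(\BA)$, and all of them are of symplectic type. By adding some of them to the list, we may assume that $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ has degree $8$.

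Let $\pi$ be the globally generic cuspidal representation given by Theorem \ref{descent}. By Theorem \ref{bessel}, there are infinitely many fields $E$ with the prescribed completions such that $\pi$ has a nonzero $(E,\Lambda)$-Bessel period with $\Lambda^2\ne1$. For each of them, Theorem \ref{ggp} shows that
$$L(s,\Pi\times\tau_\Lambda)=\prod_{i=1}^rL(s,\Pi_i\times\tau_\Lambda)$$
is nonzero at $s=1/2$. Each factor is the Rankin--Selberg $L$-function of two unitary cuspidal representations, so it is holomorphic at $1/2$. Hence each factor is nonzero there.
\end{proof}

The local exponents of $\Pi_i$ are less than $1/2$ in absolute value, and $\tau_\Lambda$ is tempered. So all local factors are finite and nonzero at $1/2$, and the theorem holds equally for complete and for partial $L$-functions.

\begin{cor}
\begin{enumerate}
\item Let $\pi_1,\dots,\pi_4$ be cuspidal representations of $\PGL_2(\BA)$. Infinitely many quadratic fields $E/F$ have an anticyclotomic character $\Lambda$ such that $\Lambda^2\ne1$ and
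$$\prod_{i=1}^4L(1/2,\pi_i\times\tau_\Lambda)\ne0.$$
\item Let $\sigma$ be the cuspidal representation of $\PGL_2(\BA_{\mathbb Q})$ attached to a holomorphic newform of weight at least $2$ with trivial character and without complex multiplication. Infinitely many quadratic fields have an anticyclotomic character $\Lambda$ such that $\Lambda^2\ne1$ and $L(1/2,\mathrm{Sym}^7\sigma\times\tau_\Lambda)\ne0$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) is the case $r=4$ of Theorem \ref{main}. For (2), all symmetric powers of $\sigma$ are cuspidal automorphic by Newton and Thorne \cite{NT}. Since $\wedge^2\mathrm{Sym}^7=1\oplus\mathrm{Sym}^4\oplus\mathrm{Sym}^8\oplus\mathrm{Sym}^{12}$, the representation $\mathrm{Sym}^7\sigma$ is of symplectic type.
\end{proof}

\noindent\textbf{Remark:} For even $n$, the partition $(n,n,1)$ gives an automorphic function on $\widetilde\SL_2$ from a cusp form on $\SO_{2n+1}$. Its constant term is an integral over a unipotent group of dimension $n^2-n/2$. The analogue of $\fc_3$ has dimension $n^2-2$, and an exchange of roots preserves dimension. This is why our argument stops at $n=4$.

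\end{document}
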